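\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\IP}[2]{\langle #1,#2\rangle}

\title{The Paramagnetic Corridor of the Two-Dimensional ANNNI Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ANNNI model is the Ising model on $\Z^2$ with ferromagnetic nearest-neighbour couplings $J_0$ (vertical) and $J_1$ (horizontal), and an antiferromagnetic coupling $J_2$ between horizontal second neighbours. We prove the 1981 prediction that its paramagnetic phase reaches zero temperature at the multiphase point $J_1=2J_2$. At all low temperatures $T$, near a curve
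\[
J_1=2J_2+Te^{-2J_0/T}(1+o(1)),
\]
there is exactly one periodic Gibbs measure, its correlations decay exponentially, and the free energy is analytic. When $J_0/J_2$ is large, this corridor continues to infinite temperature and separates the ferromagnet from the antiphase. The proof represents the model as a signed perturbation of a kinetic Ising chain.
\end{abstract}

\maketitle

\section{Introduction and overview}

\subsection{Competing interactions}

Take the Ising ferromagnet on the square lattice, and ask in addition that spins two steps apart in the same row disagree. The resulting Hamiltonian is
\begin{equation}\label{eq:H}
\mathcal H(s)=-J_0\sum_{x,y}s_{x,y}s_{x,y+1}-J_1\sum_{x,y}s_{x,y}s_{x+1,y}+J_2\sum_{x,y}s_{x,y}s_{x+2,y},\qquad s_{x,y}=\pm1,
\end{equation}
with $J_0,J_2>0$. This is the axial next-nearest-neighbour Ising, or \textbf{ANNNI}, model, which goes back to Elliott \cite{E}. For $J_1>2J_2$ its ground states are constant. For $0<J_1<2J_2$ their rows repeat the \textbf{antiphase} pattern $++--$. At the \textbf{multiphase point} $J_1=2J_2$, any row without an isolated spin, repeated vertically, is a ground state.

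What thermal fluctuations make of this degeneracy depends on the dimension. In three dimensions, Fisher and Selke \cite{FS} found infinitely many ordered phases emerging from the multiphase point, and a rigorous contour analysis was begun by Dinaburg and Sinai \cite{DS}. There the ferromagnet is expected to border on modulated phases up to a \textbf{Lifshitz point}, where both meet the paramagnet. Selke's survey \cite{S} describes these results and their applications to magnets, alloys and adsorbed layers.

\subsection{Walls and dislocations}

Early simulations of the planar model \cite{HLSS,SF} also suggested a Lifshitz point at positive temperature. In 1981, Villain and Bak \cite{VB} and Coppersmith, Fisher, Halperin, Lee and Brinkman \cite{CFHLB} argued for a different picture. At low temperature a configuration is a family of nearly vertical domain walls, which occasionally end in pairs at dislocations. However rare dislocations may be, they should destroy order when the walls are sparse. A narrow paramagnetic corridor should therefore run down to zero temperature, between the ferromagnet and a `floating' phase with algebraically decaying correlations.

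The closest exact result is due to Peschel and Emery \cite{PE}. They studied the Hamiltonian limit, in which the vertical direction is continuous, and found a line on which the model is a kinetic Ising chain. The spectral gap on that line is studied in \cite{KST}. This solution relies on an exact cancellation that is lost on $\Z^2$. For the lattice model the evidence has been heuristic or numerical; see Hu and Charbonneau \cite{HC} and Keiser and Machta \cite{KM} for recent computations and for the history of conflicting simulations. We know of no earlier proof that \eqref{eq:H} is paramagnetic at arbitrarily low temperatures, for any fixed $J_0$ and $J_2$.

The difficulty is that the expected corridor is exponentially thin in $1/T$, while its correlation lengths are exponentially large. The usual high- and low-temperature expansions do not reach it.

\subsection{The paramagnetic corridor}

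We construct the corridor by comparing the transfer matrix with a Markov process that has the same large length scales. In words, our result is the following.

\begin{thm}
For all $J_0,J_2>0$, the paramagnetic phase of the ANNNI model on $\Z^2$ contains a neighbourhood of a curve ending at the multiphase point at zero temperature. If $J_0/J_2$ is large enough, this curve extends through all temperatures.
\end{thm}

Theorems \ref{thm:low} and \ref{thm:all} are the precise versions of these two statements. We do not address the existence of the floating phase, nor intermediate temperatures when $J_0/J_2$ is moderate.

\subsection{Overview of the article}
\begin{itemize}
\item Section \ref{sec:statements} contains our foundational theorem and an outline of its proof.
\item Section \ref{sec:app} draws the consequences for the phase diagram.
\item Section \ref{sec:def} introduces the transfer matrix and the kinetic Ising chain.
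\item Section \ref{sec:stab} develops a cluster expansion for signed perturbations of this chain.
\item Section \ref{sec:normal} shows that the transfer matrix is similar to such a perturbation, which completes the proof.
\end{itemize}

\section{Statements of our main results}\label{sec:statements}

\subsection{Foundational results}

A Gibbs measure is \textbf{periodic} if it is invariant under $k\Z^2$ for some $k\ge1$. We call the model \textbf{paramagnetic} at given parameter values if:
\begin{enumerate}
\item[(P1)] there is exactly one periodic Gibbs measure $\mu$;
\item[(P2)] there is $\gamma>0$ such that, for all local functions $F$ and $F'$, the covariance under $\mu$ of $F$ and the translate of $F'$ by $u\in\Z^2$ is $O(e^{-\gamma|u|})$;
\item[(P3)] the free energy is analytic near these values, jointly in the couplings and a uniform external field near zero.
\end{enumerate}

With $\beta=1/T$, we use the coordinates
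\begin{equation}\label{eq:coords}
\tanh\eps=e^{-2\beta J_0},\qquad \lambda=4\beta J_2,\qquad \theta=\beta(4J_2-2J_1).
\end{equation}
The \textbf{wall fugacity} is the unique solution $\rho\in(0,1)$ of
\begin{equation}\label{eq:rho}
\eps(1-\rho)^2=2\rho\tanh(\lambda/2).
\end{equation}
In Section \ref{sec:normal} we construct, by a finite recursion, continuous functions $\vartheta_2,\vartheta_3,\vartheta_4$ on $[0,\infty)$ satisfying
\begin{equation}\label{eq:vartheta}
\vartheta_k(0)=0,\qquad |\vartheta_k(\lambda)|\le C(1+\lambda)^C.
\end{equation}
The centre of the corridor is given by
\begin{equation}\label{eq:thetastar}
\theta_*(\eps,\lambda):=-2\eps(1-\rho)+(1-e^{-\lambda})\sum_{k=2}^4\vartheta_k(\lambda)\rho^k .
\end{equation}

\begin{thm}\label{thm:main}
There are absolute constants $\eps_0,c>0$ such that the model is paramagnetic whenever
\[
0<\eps\le\eps_0,\qquad 0<\lambda\le(\log\eps)^2,\qquad |\theta-\theta_*(\eps,\lambda)|\le c\,\eps\rho^{7/2}.
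\]
\end{thm}

\subsection{Proof ideas: normal forms, signed weights and random blocks}

Our reference process is a one-dimensional spin system whose walls hop at rate $\eps$ and have density about $\rho$. It forgets its surroundings over distances of order $\rho^{-1}$ and times of order $\eps^{-1}\rho^{-2}$. It should therefore tolerate errors that are much smaller than $\eps\rho^3$ per site. The difference between this process and the ANNNI model is far larger, and we deal with it in two steps.

The first step is a change of basis, of the type used by Datta, Fern\'andez, Fr\"ohlich and Rey-Bellet \cite{DFFR} and by Abanin, De Roeck, Ho and Huveneers \cite{ADHH}. It sums out isolated spins, at the price of introducing signed weights. The choice \eqref{eq:rho} matches the rates at which the two models create dislocations, and \eqref{eq:thetastar} matches their costs per wall. Up to an error $o(\eps\rho^{7/2})$, what remains is small relative to the Dirichlet form of the reference process.

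The second step is a cluster expansion under this relative bound. Following an idea of Yarotsky \cite{Y}, we attach a complex coupling to each space-time block and obtain small factors from Cauchy's estimate. Locality comes from the monotone coupling of the reference process, in the spirit of Martinelli and Olivieri \cite{MO}. The two can be combined because the relative bound controls a second moment with respect to the random updates.

\section{Applications of our main results}\label{sec:app}

Fix $J_0,J_2>0$, and define the continuous curve
\[
J_1^*(T):=2J_2-\tfrac T2\,\theta_*(\eps,\lambda),\qquad T>0.
\]

\subsection{The corridor at low temperature}

\begin{thm}\label{thm:low}
There is $T_0=T_0(J_0,J_2)>0$ such that the model is paramagnetic on an open neighbourhood of $\{(J_1^*(T),T):0<T<T_0\}$. As $T\to0$,
\[
J_1^*(T)=2J_2+Te^{-2J_0/T}(1+o(1)).
\]
\end{thm}

\begin{proof}
By \eqref{eq:coords},
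\begin{equation}\label{eq:lam}
\lambda=(2J_2/J_0)\log\coth\eps .
\end{equation}
Thus $\eps<\eps_0$ and $\lambda<(\log\eps)^2$ for small $T$, and Theorem \ref{thm:main} applies. As $T\to0$ we have $\eps\sim e^{-2J_0/T}$ and $\rho\sim\eps/2$, so $\theta_*\sim-2\eps$ by \eqref{eq:vartheta}.
\end{proof}

Simulations usually take $J_0=J_1$ and vary $\kappa=J_2/J_1$. Solving $\theta=\theta_*$ for $\kappa$ by the intermediate value theorem gives, at every low temperature, a paramagnetic interval around a point
\[
\kappa=\frac12-\frac{T}{2J_1}e^{-2J_1/T}(1+o(1)).
\]

\subsection{The corridor at all temperatures}

\begin{thm}\label{thm:all}
If $J_0/J_2$ exceeds an absolute constant, then the model is paramagnetic on an open neighbourhood of the whole curve $\{(J_1^*(T),T):0<T<\infty\}$.
\end{thm}

\begin{proof}
For $\eps<\eps_0$, use Theorem \ref{thm:main} and \eqref{eq:lam}. For $\eps\ge\eps_0$, the coupling $\beta J_0$ lies in a fixed compact interval, and \eqref{eq:lam} shows that $\lambda$ and $\eps\lambda$ are both $O(J_2/J_0)$. By \eqref{eq:rho} we have $\eps(1-\rho)\le\sqrt{\eps\lambda}$. Hence $\beta J_1^*$ and $\beta J_2$ tend to zero with $J_2/J_0$, uniformly in this range.

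When $J_1=J_2=0$ the model consists of independent Ising chains. The influence of a boundary spin then decays exponentially with distance, uniformly over all finite volumes. Such interactions are called completely analytical. By Dobrushin and Shlosman \cite{DSh}, they form an open set among interactions of a given range, and they satisfy (P1)--(P3). Compactness finishes the proof.
\end{proof}

For such couplings, every path in the half-plane $T>0$ from the low-temperature ferromagnet to the low-temperature antiphase crosses the paramagnet. This excludes the phase diagram in which a line separating the ferromagnetic and modulated phases joins the multiphase point to a Lifshitz point.

\subsection{Absence of modulated order}

Incommensurate order could be carried by Gibbs measures that are not periodic. Although (P1) concerns only periodic measures, it rules out such order.

\begin{cor}
At a paramagnetic point, let $\mu'$ be any Gibbs measure. Then
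\[
\lim_{n\to\infty}\frac1{(2n+1)^2}\sum_{u\in[-n,n]^2}\mu'(s_us_{u+v})=\mu(s_0s_v)\qquad\text{for all }v\in\Z^2 .
\]
The Fourier transform in $v$ of this limit is real-analytic, so it has no Bragg peak at any wave vector.
\end{cor}

\begin{proof}
Any limit point of the spatial averages of $\mu'$ is a translation-invariant Gibbs measure, and so equals $\mu$. By uniqueness $\mu$ is invariant under the global spin flip. Hence $\mu(s_0s_v)$ decays exponentially by (P2).
\end{proof}

\section{Transfer matrices and kinetic Ising chains}\label{sec:def}

\subsection{Definitions}

We work with rows on the ring $\Z_L$, for large $L$, and with operators on $\ell^2(\{\pm1\}^{\Z_L})$. Constants do not depend on $L$ unless indicated. Let $X_x$ flip the spin at $x$, and put
\[
n_x=1_{\{s_x\ne s_{x+1}\}},\qquad d_x=n_{x-1}n_x,\qquad m_x=n_{x-1}+n_x-2d_x .
\]
Thus $n_x$ indicates a wall, $d_x$ an isolated spin, and $m_x$ a spin adjacent to exactly one wall. Write $X$, $N$ and $D$ for the sums over $x$ of $X_x$, $n_x$ and $d_x$. Up to a constant factor, the row-to-row transfer matrix of \eqref{eq:H} is
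\begin{equation}\label{eq:T}
\T=e^{-\lambda D}e^{\theta N}e^{\eps X}.
\end{equation}

An \textbf{interaction} is a family $\Phi=(\Phi_J)$ of operators supported on arcs $J\subseteq\Z_L$, where the whole ring counts as an arc. It represents the operator $\sum_J\Phi_J$, which we also call $\Phi$. Set
\[
\|\Phi\|_a:=\max_x\sum_{J\ni x}e^{a|J|}\|\Phi_J\| .
\]
Commutators are taken term by term: $[\Phi_J,\Psi_{J'}]$ is assigned to $J\cup J'$ when $J$ and $J'$ meet.

\begin{lemma}\label{lem:conj}
If $a\ge1$ and $\|\Phi\|_a\le1/8$, then the commutator series for $e^\Phi\Psi e^{-\Phi}$ converges in $\|\cdot\|_{a-1}$, and
\[
\|e^{\Phi}\Psi e^{-\Phi}-\Psi\|_{a-1}\le8\|\Phi\|_a\|\Psi\|_a .
\]
Every term arising from $\Psi_J$ is assigned to an arc containing $J$.
\end{lemma}

\begin{proof}
Since $|J|e^{-\eta|J|}\le1/(e\eta)$, we have $\|[\Phi,\Psi]\|_{a-\eta}\le\frac4{e\eta}\|\Phi\|_a\|\Psi\|_a$. Apply this $n$ times with $\eta=1/n$. The $n$-fold commutator then has norm at most $n!\,(4\|\Phi\|_a)^n\|\Psi\|_a$. Divide by $n!$ and sum.
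\end{proof}

We say that an operator $R$ is \textbf{$\delta$-small} if $R=U(1)$, where $U(0)=1$ and $U'(t)=\Psi(t)U(t)$ for interactions with $\int_0^1\|\Psi(t)\|_1\,dt\le\delta$. We call $\Psi$ the generator of $R$. The product of a $\delta$-small and a $\delta'$-small operator is $(\delta+\delta')$-small.

\subsection{The reference process}

Let $0<\eps,\rho\le1$ and
\begin{equation}\label{eq:b}
\eps\le b\le\eps\rho^{-2}.
\end{equation}
In the \textbf{kinetic Ising chain}, the spin at $x$ flips at a rate $c_x$ equal to $\rho^2b$, $\eps$ or $b$, according as it is adjacent to zero, one or two walls. Each single-site generator is reversible for the probability measure $\pi\propto\rho^N$. Put $\Omega=\sqrt\pi$. The unitary map $f\mapsto\Omega f$ from $L^2(\pi)$ to $\ell^2$ turns this generator into $-h_x$, where
\begin{equation}\label{eq:h}
h_x=c_x-\bigl(\eps m_x+\rho b(1-m_x)\bigr)X_x\ \ge0 .
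\end{equation}
We write $h=\sum_xh_x$.

For an integer $r\ge2$, consider $\sum_{|y|<r}h_y$ acting on the spins in $[-r,r]$. Its kernel has an orthonormal basis $\Omega_{++},\Omega_{+-},\Omega_{-+},\Omega_{--}$, obtained by restricting $\rho^{N/2}$ to given values of $(s_{-r},s_r)$ and normalising. Let $\Pi_\rho$ be the orthogonal projection onto this kernel. The four vectors are analytic in $\rho$ at $0$. At $\rho=0$, $\Omega_{++}$ is the constant configuration and $\Omega_{+-}$ is the uniform superposition of the $2r$ configurations with one wall.

\begin{lemma}\label{lem:gap}
\textup{(a)} On any interval with frozen boundary spins, the chain has spectral gap at least $\eps\rho^2$.

\textup{(b)} There is $\gamma_r>0$, depending only on $r$, such that $\sum_{|y|<r}h_y\ge\gamma_r\eps(1-\Pi_\rho)$.
\end{lemma}

\begin{proof}
The heat-bath rates for $\pi$ are $\rho^2/(1+\rho^2)$, $1/2$ and $1/(1+\rho^2)$. Our rates are at least $\eps$ times these, so it suffices to treat the heat-bath chain.

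A heat-bath update gives $s_x$ the mean $\frac{1-\rho^2}{2(1+\rho^2)}(s_{x-1}+s_{x+1})$. Under the monotone coupling, the expected number of disagreements therefore decays at rate at least $2\rho^2/(1+\rho^2)\ge\rho^2$. This gives (a).

The symmetrised heat-bath operator on $[-r,r]$ is continuous in $\rho\in[0,1]$. At $\rho=0$ it preserves $N$ and the end spins. On each sector it is half the Laplacian of the connected graph of wall hops, plus $\sum_{|y|<r}d_y$. The last term is not identically zero when $N\ge2$. So the kernel has dimension four for every $\rho\in[0,1]$, and (b) follows by compactness.
\end{proof}

\section{Signed perturbations of the kinetic Ising chain}\label{sec:stab}

\subsection{The polymer representation}

Fix $r$. Given constants $A$ and $c_0$, set
\[
\ell=\lceil A\rho^{-9/8}\rceil,\qquad\tau=\lceil A^2\eps^{-1}\rho^{-9/4}\rceil,\qquad\delta=c_0\eps\rho^{7/2}.
\]
For $A\ge1$ we have $\delta\ell\tau\le4A^3c_0$. Let $L$ be a large multiple of $\ell$, and tile $\Z_L\times\mathbb R$ by \textbf{blocks} of $\ell$ sites and duration $\tau$. Distances between blocks are $\ell^\infty$ distances in the block lattice. A \textbf{polymer} is a finite connected set of blocks. Two polymers are \textbf{compatible} if their distance is at least two.

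We call an operator $B$ \textbf{admissible} if $B=-h+\sum_xW_x+\Phi$, where $\|\Phi\|_1\le\delta$, each $W_x$ is supported in $[x-r,x+r]$, and
\begin{equation}\label{eq:rel}
|\IP v{W_xv}|\le\frac{c_0}{2r}\sum_{|y-x|<r}\IP v{h_yv}+\delta\|v\|^2\qquad\text{for all complex }v .
\end{equation}
No sign or symmetry condition is imposed on $W_x$ or $\Phi$.

\begin{proposition}\label{prop:polymer}
There are $A$ and $c_0>0$, depending only on $r$, such that the following holds. Let $B$ be admissible and let $R_0,\dots,R_M$ be $\delta$-small. Then
\[
Z:=\IP\Omega{R_0e^BR_1e^B\cdots e^BR_M\Omega}=\sum_{\{\Gamma_j\}\ \mathrm{compatible}}\ \prod_jw(\Gamma_j),\qquad |w(\Gamma)|\le e^{-10|\Gamma|}.
\]
Here $R_y$ is placed at time $y$, and $B$ acts during $[0,M]$. The weight $w(\Gamma)$ vanishes unless $\Gamma$ meets these times. It depends only on those terms of $\sum_xW_x$, of $\Phi$ and of the generators of the $R_y$ that lie inside $\Gamma$, and it depends on them analytically.
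\end{proposition}

We fix an absolute constant $q>0$ with $3q^{1/49}\le e^{-10}$, and put $K=1+2/q$. We will choose $A$ large, and then $c_0$ small.

\subsection{Good blocks}

Place Poisson marks at rate $2b$ on each line $\{x\}\times\mathbb R$, with independent uniform labels in $[0,1]$. A mark sets $s_x=+1$ if its label is at most $p_x(s)$, and $s_x=-1$ otherwise. Here $p_x=c_x/(2b)$ when $s_x=-1$, and $p_x=1-c_x/(2b)$ when $s_x=+1$. This realises the kinetic Ising chain. By \eqref{eq:b} the function $p_x$ is nondecreasing, so each update is monotone.

Given a block $\bb$, consider the $3\ell$ sites of $\bb$ and its two horizontal neighbours. Run two copies $s^\pm$ of the chain on these sites, from time $\tau$ before the start of $\bb$. All initial and boundary spins of $s^\pm$ equal $\pm1$. We call $\bb$ \textbf{good} if $s^+=s^-$ throughout $\bb$, and \textbf{bad} otherwise.

Goodness depends only on the marks within distance one of $\bb$. If $\bb$ is good, then all trajectories that follow these marks coincide on $\bb$, since they lie between $s^-$ and $s^+$.

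\begin{lemma}\label{lem:good}
The probability that a block is bad tends to zero as $A\to\infty$, uniformly in $\eps$, $\rho$ and $b$.
\end{lemma}

\begin{proof}
Let $\pi^+$ be the stationary law of $s^+$. The constant configuration has mass at least $(1+\rho)^{-3\ell-1}\ge e^{-4\rho\ell}$. By Lemma \ref{lem:gap}(a), after time $t$ we have
\[
|\E s_x^+(t)-\pi^+(s_x)|\le e^{2\rho\ell-\eps\rho^2t}.
\]
If $x$ is at distances $j,k\ge\ell$ from the boundary spins, then
\[
\pi^+(s_x)=\frac{u^j+u^k}{1+u^{j+k}}\le2e^{-2\rho\ell},\qquad u=\frac{1-\rho}{1+\rho}.
\]
By symmetry, $\mathbb P(s_x^+(t)\ne s_x^-(t))=\E s_x^+(t)$. For $A\ge8$ and $t\ge\tau$, this is at most $3e^{-2\rho\ell}$.

A disagreement at $x$ during $[\tau,2\tau]$ is present either at time $2\tau$ or just before a mark at $x$ in that interval. The probability that $\bb$ is bad is therefore at most
\[
3\ell(1+2b\tau)e^{-2\rho\ell}\le CA^3\rho^{-6}\exp(-2A\rho^{-1/8}). \qedhere
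\]
\end{proof}

Choose $A\ge\max(2r+1,\log K)$ so that this probability is at most $q^{50}$. Any $n$ blocks include $n/25$ at mutual distance at least three. Hence
\begin{equation}\label{eq:bad}
\mathbb P(n\text{ given blocks are all bad})\le q^{2n}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:polymer}}

Let $I$ be a finite set of blocks and let $\zeta\in\mathbb C^I$, extended by zero outside $I$. At each time, multiply every term of $\sum_xW_x$, of $\Phi$ and of the generators of the $R_y$ by $\prod\zeta_\bb$. The product is over the blocks met by the arc of that term, the arc of $W_x$ being $[x-r,x+r]$. Call the resulting partition function $Z(\zeta)$. Only terms lying inside $I$ survive.

We now define a random version $Z_I(\zeta)$ of $Z(\zeta)$. Work in $L^2(\pi)$, with time increasing from left to right in operator products. Inside $I$, keep all generators as they are. Outside $I$, replace the Markov generators $-h_x$ by the marks: a mark with update map $\varphi$ acts as $f\mapsto f\circ\varphi$. Start from the law $\pi$ at a very early time. Averaging over the marks restores the generators, so $\E Z_I(\zeta)=Z(\zeta)$.

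\begin{lemma}\label{lem:moment}
If $c_0$ is small enough and all $|\zeta_\bb|\le K$, then $(\E|Z_I(\zeta)|^2)^{1/2}\le2^{|I|}$.
\end{lemma}

\begin{proof}
Apply the factors, from right to left, to the constant function $1$, and let $f$ be the current random function. The marks at $x$ contribute $\E\,\pi(\mathcal L_x|f|^2)$ to the rate of change of $\E\|f\|^2$, where $\mathcal L_x$ is the single-site Markov generator. This is zero, since $\mathcal L_x$ preserves $\pi$.

Suppose that $n$ blocks of $I$ are present at the current time. A term $W_x$ meets at most two blocks, so its coefficient has modulus at most $K^2$. If that coefficient is nonzero, then every $h_y$ appearing in \eqref{eq:rel} has been kept. When $K^2c_0\le1$, these $h_y$ absorb the first term of \eqref{eq:rel}. The coefficient of $\Phi_J$ has modulus at most $K^{2+|J|/\ell}\le K^2e^{|J|}$. Hence the real part of the quadratic form of the generator inside $I$ is at most $2K^2\delta\ell n\|f\|^2$. In the same way, the modified $R_y$ has norm at most $e^{K^2\delta\ell n}$.

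By Gr\"onwall's inequality, the final value of $(\E\|f\|^2)^{1/2}$ is at most $\exp(3K^2\delta\ell\tau|I|)$. This is at most $2^{|I|}$ for small $c_0$. Finally, $|Z_I(\zeta)|=|\pi(f)|\le\|f\|$.
\end{proof}

Let $\mathcal C(I)$ consist of $I$ and all blocks that can be reached from $I$ by steps of length at most two onto bad blocks. It is almost surely finite by \eqref{eq:bad}. Let $\Gamma(I)$ be the set of blocks within distance three of $\mathcal C(I)$. Then $\Gamma(I)=\bigcup_{\bb\in I}\Gamma(\{\bb\})$, and each $\Gamma(\{\bb\})$ is connected.

\begin{lemma}\label{lem:local}
For any $\Gamma$, the event $\{\Gamma(I)=\Gamma\}$, and the value of $Z_I(\zeta)$ on this event, depend only on the marks in $\Gamma$. If $\Gamma(I)$ has components $\Gamma_j$, then $Z_I(\zeta)=\prod_jZ_{I\cap\Gamma_j}(\zeta)$.
\end{lemma}

\begin{proof}
To find $\mathcal C(I)$ one tests only blocks within distance two of it. These tests use only marks within distance three. This proves the claim about the event.

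Expand $Z_I(\zeta)$ in its Dyson series, as an integral over spin trajectories with complex weights. Outside $I$ the spins follow the marks. The weight of a trajectory is a product of local factors, which involve only the spins in $I$ and the sites adjacent to it.

A block at distance exactly two from $\mathcal C(I)$ is good, and no block within distance one of it lies in $I$. So all trajectories agree on these blocks, with values determined by the marks in $\Gamma(I)$. These values supply the initial and boundary data for the region within distance one of $\mathcal C(I)$. The parts of that region in different components $\Gamma_j$ are therefore summed separately. The sum over the $j$th part is $Z_{I\cap\Gamma_j}(\zeta)$, by the same description applied to $I\cap\Gamma_j$.
\end{proof}

In particular, $Z_I(\zeta)$ does not depend on the starting time once this precedes $\Gamma(I)$. We take the starting time to $-\infty$. The bound of Lemma \ref{lem:moment} persists by Fatou's lemma, and the identity $\E Z_I(\zeta)=Z(\zeta)$ persists by uniform integrability.

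\begin{proof}[Proof of Proposition \ref{prop:polymer}]
Put $\Delta_I=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}Z_I(1_{I'})$. Inclusion--exclusion gives $Z=\sum_I\E\Delta_I$, where $I$ ranges over sets of blocks meeting the times $[0,M]$.

Now $\Delta_I$ is the sum of those Taylor coefficients of $Z_I(\zeta)$ in which every $\zeta_\bb$ occurs. By Cauchy's estimate and Lemma \ref{lem:moment},
\begin{equation}\label{eq:Delta}
(\E|\Delta_I|^2)^{1/2}\le\Bigl(\frac2{K-1}\Bigr)^{|I|}=q^{|I|}.
\end{equation}
For a polymer $\Gamma$, define
\[
w(\Gamma)=\sum_{I\subseteq\Gamma}\E\bigl[\Delta_I1_{\{\Gamma(I)=\Gamma\}}\bigr].
\]
The set $\Gamma(I)$ has prescribed compatible components $\Gamma_j$ exactly when $I\subseteq\bigcup_j\Gamma_j$ and $\Gamma(I\cap\Gamma_j)=\Gamma_j$ for every $j$. In that case $\Delta_I=\prod_j\Delta_{I\cap\Gamma_j}$ by Lemma \ref{lem:local}. Marks in different $\Gamma_j$ are independent, and so we obtain the polymer representation of $Z$. The locality and analyticity of $w(\Gamma)$ follow from its definition and \eqref{eq:Delta}.

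To bound $w(\Gamma)$, sum over $I$ and over the value $\mathcal C$ of $\mathcal C(I)$. There are at most $3^{|\Gamma|}$ such pairs, and $|\mathcal C|\ge|\Gamma|/49$. By the Cauchy--Schwarz inequality, \eqref{eq:bad} and \eqref{eq:Delta}, each pair contributes at most $q^{|I|}q^{|\mathcal C\setminus I|}$. Thus $|w(\Gamma)|\le(3q^{1/49})^{|\Gamma|}\le e^{-10|\Gamma|}$.
\end{proof}

\subsection{A criterion for paramagnetism}

At most $(8e)^k$ polymers of size $k$ contain a given block. Hence
\[
\sum_{\Gamma'\text{ incompatible with }\Gamma}|w(\Gamma')|e^{2|\Gamma'|}\le|\Gamma| .
\]
Under this condition, the theorem of Koteck\'y and Preiss \cite{KP} gives $Z\ne0$ and
\begin{equation}\label{eq:KP}
\log Z=\sum_{V}\phi(V),\qquad\sum_{V\ni\bb}|\phi(V)|e^{|V|}\le1\quad\text{for every block }\bb .
\end{equation}
Here $V$ runs over connected sets of blocks, and $\phi(V)$ is an analytic function of the weights of the polymers inside $V$.

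\begin{proposition}\label{prop:criterion}
Suppose that, for all large $L$,
\begin{equation}\label{eq:form}
S\T S^{-1}=e^{\alpha L}R'e^BR'',
\end{equation}
where $\alpha$ is a real constant, $B$ is admissible, $R'$ and $R''$ are $\delta/4$-small, and $S$ is a product of at most four exponentials of interactions with $\|\cdot\|_{30}\le1/8$. Then the model is paramagnetic.
\end{proposition}

\begin{proof}
Write $\widetilde\T=R'e^BR''$ and $Z_M=\IP\Omega{\widetilde\T^M\Omega}$. For $O$ supported on an arc $J$, put $\widetilde O=SOS^{-1}$. By Lemma \ref{lem:conj}, $e^{\eta\widetilde O}$ is $\delta/8$-small for $\eta$ in a complex disc whose radius depends only on $\delta$, $|J|$ and $\|O\|$. If we insert it into $Z_M$, then $\phi(V)$ depends on $\eta$ only when $V$ covers $J$ at the time of insertion.

Insert two such factors, with parameters $\eta$ and $\eta'$. By \eqref{eq:KP} and Cauchy's estimate, at $\eta=\eta'=0$ we have
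\begin{equation}\label{eq:deriv}
|\partial_\eta\log Z|\le C,\qquad|\partial_\eta\partial_{\eta'}\log Z|\le Ce^{-d},
\end{equation}
where $d$ is the distance in blocks between the insertions.

We first identify the limit $M\to\infty$. Insert arbitrary operators on the ring at times $0$ and $M$. Then \eqref{eq:deriv} gives $\|\widetilde\T^M\|\le C_L|Z_M|$. The matrix $\T$ has positive entries, so its Perron eigenvalue is simple and dominant. It follows that the corresponding spectral projection of $\widetilde\T$ has a nonzero matrix element between $\Omega$ and itself. Consequently, insertions far from both ends compute expectations in the Gibbs measure on $\Z_L\times\Z$, and $M^{-1}\log|Z_M|$ computes its free energy.

Next, local functions correspond to local insertions. A product of local functions $f_0,\dots,f_k$ of consecutive rows is represented by
\[
O=f_0\,(\T f_1\T^{-1})\cdots(\T^kf_k\T^{-k}),
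\]
and we extend this by linearity. By \eqref{eq:T}, conjugation by $\T$ enlarges a support by at most two sites on each side. So the norm and the size of the support of $O$ do not depend on $L$. A product of distant functions is represented by making the corresponding insertions. Hence \eqref{eq:deriv} gives exponential decay of covariances on the cylinder, uniformly over multiples $L$ of $\ell$. Any limit point $\mu$ as $L\to\infty$ is a translation-invariant Gibbs measure satisfying (P2).

Let $\mu'$ be a periodic Gibbs measure and let $F$ be local. Take a large $k$ such that $\mu'$ is $k\Z^2$-invariant, and let $L$ be a multiple of $k\ell$. Multiply the Gibbs weight by all $k\Z^2$-translates of $e^{\eta F}$, and let $p(\eta)$ be the resulting pressure. This inserts, in every $k$th row, operators of the form $1+O(\eta)$ with disjoint supports. After conjugation by $S$, their product is $\delta/4$-small for small complex $\eta$.

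By \eqref{eq:KP}, the functions $(LM)^{-1}\log Z$ are analytic and uniformly bounded in a fixed disc. For real $\eta$, the Perron argument applied to $k$ rows shows that they converge to $p(\eta)$, up to an additive constant, as $M\to\infty$ and then $L\to\infty$. By Vitali's theorem, $p$ is analytic near $0$. The variational principle \cite[Chapter 15]{G} gives
\[
p(\eta)\ge p(0)+\eta k^{-2}\mu'(F).
\]
Thus $\mu'(F)=k^2p'(0)$. The same holds for $\mu$, and (P1) follows.

Finally, a small complex change of the couplings and the field multiplies $\T$ by exponentials of small multiples of $D$, $N$, $X$ and $\sum_xs_x$. The same use of Vitali's theorem gives (P3).
\end{proof}

\section{A normal form for the transfer matrix}\label{sec:normal}

It remains to establish \eqref{eq:form}. The main work concerns small $\rho$.

\subsection{Definitions}

We take $\rho$ and $\lambda$ as independent parameters, and put
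\[
\nu=e^{-\lambda},\qquad\sigma=1-\nu,\qquad\Lambda=\lambda/\sigma\in[1,1+\lambda],
\]
with $\Lambda=1$ when $\nu=1$. Then $\eps=\sigma\hat\eps$ and $\theta_*=\sigma\hat\theta$, where
\[
\hat\eps=\frac{2\rho}{(1+\nu)(1-\rho)^2}=\sum_{k\ge1}\hat\eps_k\rho^k,\qquad\hat\theta=-2(1-\rho)\hat\eps+\sum_{k=2}^4\vartheta_k\rho^k .
\]
For now the $\vartheta_k$ are free real parameters. Note that $\sigma\rho\le\eps$. Let $\T_*$ be \eqref{eq:T} with $\theta=\theta_*$, and let $h$ be given by \eqref{eq:h} with
\[
b=\lambda+(2-\rho)\eps .
\]
Then $-h/\sigma=-\Lambda D+\sum_{k\ge1}\rho^kY_k$, where the $Y_k$ are symmetric and
\begin{equation}\label{eq:Y1}
Y_1=-2\hat\eps_1N+\sum_x\bigl(\hat\eps_1m_x+\Lambda(1-m_x)\bigr)X_x .
\end{equation}
The operator $h/\sigma$ extends continuously to $\nu=1$. There $b/\sigma=\hat\eps/\rho$, and \eqref{eq:h} becomes the identity of Peschel and Emery \cite{PE}:
\begin{equation}\label{eq:PE}
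-h/\sigma=-D-2(1-\rho)\hat\eps N+\hat\eps X-\hat\eps\rho L\qquad(\nu=1).
\end{equation}

Let $\mathcal A$ be the Lie algebra of sums of all translates of real local operators that commute with the global spin flip. Each $G\in\mathcal A$ is a finite sum of components $G^{(m)}\in\mathcal A$ of \textbf{degree} $m$, meaning that $[D,G^{(m)}]=mG^{(m)}$. Put
\[
G^\nu=\sum_m\nu^{|m|}G^{(m)},\qquad[m]=1+\nu+\dots+\nu^{m-1}.
\]
A single flip that changes $N$ also changes $D$. Hence $X^{(0)}$ only moves walls, and $[N,X^{(0)}]=0$.

\subsection{Summing out isolated spins}

We seek polynomials $P$, $Q$ and $\Xi$ in $\rho$, of the form $P=\sum_{k=1}^4\rho^kP_k$ and so on, with coefficients in $\mathcal A$. The components of $P$, $Q$ and $\Xi$ are to have positive, negative and zero degree respectively. We require that
\begin{equation}\label{eq:U}
U:=e^Pe^{Q^\nu}e^{\sigma\hat\theta N}e^{\sigma\hat\eps X}e^{-Q}e^{-P^\nu}\equiv e^{\sigma\Xi}\pmod{\rho^5}.
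\end{equation}
Since $P^\nu\nu^D=\nu^DP$ and $Q\nu^D=\nu^DQ^\nu$, we have the exact identity
\begin{equation}\label{eq:S1}
S_1\T_*S_1^{-1}=\nu^DU,\qquad S_1:=e^{P^\nu}e^Q .
\end{equation}

By the Baker--Campbell--Hausdorff formula, the coefficient of $\rho^k$ in $\log U$ has the form
\[
(P_k-P_k^\nu)-(Q_k-Q_k^\nu)+\sigma B_k .
\]
Here $B_k$ is a Lie polynomial in $N$, $X$ and the components of the $P_j,Q_j$ with $j<k$. Its coefficients are polynomials in $\nu$ and in the Taylor coefficients of $\hat\eps$ and $\hat\theta$. The factor $\sigma$ is present because $U=1$ identically when $\nu=1$. We therefore solve \eqref{eq:U} recursively by
\[
P_k^{(m)}=-B_k^{(m)}/[m],\qquad Q_k^{(-m)}=B_k^{(-m)}/[m]\quad(m\ge1),\qquad\Xi_k=B_k^{(0)} .
\]

In the same way, there are unique polynomials $P',Q',\Xi'$ of the same types such that
\begin{equation}\label{eq:S2}
S_2(-h/\sigma)S_2^{-1}\equiv-\Lambda D+\Xi'\pmod{\rho^5},\qquad S_2:=e^{P'}e^{Q'} .
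\end{equation}
Indeed, at order $k$ the component of degree $m$ of $P_k'+Q_k'$ enters with the nonzero factor $m\Lambda$. Define $G_1,\dots,G_4\in\mathcal A$ by
\begin{equation}\label{eq:G}
S_2^{-1}(\Xi-\Xi')S_2\equiv\sum_{k=1}^4\rho^kG_k\pmod{\rho^5}.
\end{equation}
All these coefficients have range bounded by an absolute constant. They are continuous in $\nu\in(0,1]$ and polynomial in the $\vartheta_j$, and they grow at most polynomially in $\Lambda$. For $k\ge2$, the operator $G_k-\vartheta_kN$ involves only the $\vartheta_j$ with $j<k$.

\begin{lemma}\label{lem:G}
\textup{(a)} We have $G_1=0$.

\textup{(b)} The operator $G_2$ is symmetric. It does not change the number of walls of a configuration on $\Z$ with at most one wall.

\textup{(c)} If $\nu=1$ and all $\vartheta_j=0$, then every $G_k$ is a scalar.
\end{lemma}

\begin{proof}
We have $B_1=\hat\eps_1(X-2N)$. Together with \eqref{eq:Y1}, this gives $\Xi_1=\Xi_1'=\hat\eps_1(X^{(0)}-2N)$. This proves (a), and shows that $G_2=\Xi_2-\Xi_2'$.

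Fix $m\ge1$ and put $u=\nu^m$. In units of $\hat\eps_1/[m]$, the coefficients of $\rho X^{(m)}$ and $\rho X^{(-m)}$ in the six exponents of \eqref{eq:U} are respectively
\[
(a_i)=(-1,0,0,1-u,0,u),\qquad(a_i')=(0,u,0,1-u,-1,0).
\]
They satisfy $\frac12\sum_{i<j}(a_i'a_j-a_ia_j')=\frac12(1-u^2)$. Writing $\hat\theta_2$ for the coefficient of $\rho^2$ in $\hat\theta$, we obtain
\[
\Xi_2=\hat\eps_2X^{(0)}+\hat\theta_2N+\sum_{m\ge1}\frac{\hat\eps_1^2(1+\nu^m)}{2[m]}\,[X^{(-m)},X^{(m)}].
\]
In \eqref{eq:S2}, the component of degree $m\neq0$ of $P_1'+Q_1'$ is $-Y_1^{(m)}/(m\Lambda)$. This gives
\[
\Xi_2'=Y_2^{(0)}+\sum_{m\ge1}\frac1{m\Lambda}\,[Y_1^{(-m)},Y_1^{(m)}].
\]
Both operators are symmetric, preserve $D$, and flip at most two spins.

Consider such a transition between configurations with $D=0$. One flip, or two non-adjacent flips, cannot increase $N$ without leaving an isolated spin. Two adjacent flips increase $N$ only by creating a domain of length two in the middle of six equal spins. They can be made in two orders. In each order, the first flip creates two walls and leads to $D=1$, and the second flip moves a wall. The matrix elements of $\Xi_2$ and $\Xi_2'$ for this transition are therefore
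\[
2\cdot\frac{\hat\eps_1^2(1+\nu)}2=2\hat\eps_1\qquad\text{and}\qquad2\cdot\frac{\Lambda\hat\eps_1}{\Lambda}=2\hat\eps_1 .
\]
They cancel. So $G_2$ cannot increase $N$ from a configuration with $D=0$. It also preserves the parity of $N$, and (b) follows.

For (c), subtract the identity from both sides of \eqref{eq:S1}, use \eqref{eq:U}, divide by $\sigma$ and let $\nu\to1$. This gives
\[
e^Pe^Q(-D+\hat\theta N+\hat\eps X)e^{-Q}e^{-P}\equiv-D+\Xi\pmod{\rho^5}.
\]
By \eqref{eq:PE} and the uniqueness in \eqref{eq:S2}, the difference $\Xi-\Xi'$ is a scalar.
\end{proof}

\subsection{Tuning the cost of a wall}

Each $G\in\mathcal A$ is the sum of the translates of a local operator $g$, which we choose as follows. Expand $G$ in the monomials $\prod_{x\in E}X_x\prod_{x\in E'}s_x$. From each translation class, keep the monomial with $\min E=0$, or with $\min E'=0$ if $E$ is empty. This choice is linear in $G$, sends $N$ to $n_0$, and sends scalars to scalars. The off-diagonal matrix elements of $g$ are those of $G$ whose leftmost flipped spin is at $0$.

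Let $g_k$ correspond to $G_k$. Fix an absolute constant $r$ such that all $g_k$ are supported in $[-r+2,r-2]$. This is the value of $r$ with which we apply Section \ref{sec:stab}.

\begin{lemma}\label{lem:tune}
There are continuous functions $\vartheta_k(\lambda)$ satisfying \eqref{eq:vartheta} with the following property. Up to a real scalar, $\sigma\sum_k\rho^kG_k$ is the sum of the translates of an operator $W_0$ supported in $[-r,r]$, and for $\rho\le1/2$,
\begin{equation}\label{eq:W}
|\IP v{W_0v}|\le C\Lambda^C\rho^{1/4}\Bigl(\sum_{|y|<r}\IP v{h_yv}+\eps\rho^{7/2}\|v\|^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:G}(b), $g_2$ multiplies the constant configurations by a number $\alpha_2$. It sends the sum of the one-wall configurations $|y\rangle$ with given end spins to $\sum_y(\alpha_2+\kappa_y)|y\rangle$, for some numbers $\kappa_y$. Changing $\vartheta_2$ changes $\kappa_0$ by the same amount, so we may choose $\vartheta_2$ to make $\sum_y\kappa_y=0$. Put
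\[
\tilde g_2=g_2-\alpha_2-\sum_y\kappa_yn_y .
\]
The translates of $\tilde g_2$ sum to $G_2-\alpha_2L$. Moreover $\tilde g_2\Pi_0=0$, and so $\Pi_0\tilde g_2=0$ by symmetry.

Now let
\[
g=\rho^2\tilde g_2+\rho^3(g_3-\alpha_3)+\rho^4(g_4-\alpha_4),\qquad W_0=\sigma g .
\]
The operator $g$ preserves the end spins and commutes with the global flip. So $\Pi_\rho g\Pi_\rho$ is diagonal, with entries $\IP{\Omega_{++}}{g\Omega_{++}}$ and $\IP{\Omega_{+-}}{g\Omega_{+-}}$. Both are power series starting at order $\rho^3$.

For $k=3,4$, their coefficients of $\rho^k$ are $-\alpha_k$ and $-\alpha_k+\vartheta_k/(2r)$ respectively, plus quantities fixed by the earlier choices. We choose $(\alpha_3,\vartheta_3)$ and then $(\alpha_4,\vartheta_4)$ to make these coefficients vanish. All the choices are continuous in $\nu\in(0,1]$ and polynomially bounded in $\Lambda$. At $\nu=1$, Lemma \ref{lem:G}(c) shows successively that $\vartheta_2=\vartheta_3=\vartheta_4=0$. This proves \eqref{eq:vartheta}.

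Since $\|\Pi_\rho-\Pi_0\|\le C\rho$, we now have
\[
\|g\|\le C\Lambda^C\rho^2,\qquad\|g\Pi_\rho\|+\|\Pi_\rho g\|\le C\Lambda^C\rho^3,\qquad\|\Pi_\rho g\Pi_\rho\|\le C\Lambda^C\rho^5 .
\]
Write $v^\perp=(1-\Pi_\rho)v$. As $\sigma\rho\le\eps$, these bounds give
\[
|\IP v{W_0v}|\le C\Lambda^C\eps\bigl(\rho\|v^\perp\|^2+\rho^2\|v^\perp\|\|v\|+\rho^4\|v\|^2\bigr)\le C\Lambda^C\eps\bigl(\rho^{1/4}\|v^\perp\|^2+\rho^{15/4}\|v\|^2\bigr).
\]
Lemma \ref{lem:gap}(b) turns this into \eqref{eq:W}.
\end{proof}

\subsection{The remainders}

From now on the $\vartheta_k$ are those of Lemma \ref{lem:tune}, and $S:=S_2^{-1}S_1$.

\begin{lemma}\label{lem:rem}
If $\rho\le(C\Lambda^C)^{-1}$, then
\[
S\T_*S^{-1}=\exp\Bigl(-h+\sigma\sum_k\rho^kG_k+\Phi\Bigr)R'',
\]
where $\|\Phi\|_1\le C\Lambda^C\eps\rho^4$ and $R''$ is $C\Lambda^C\eps\rho^4$-small. The four exponents in $S$ have $\|\cdot\|_{30}\le1/8$.
\end{lemma}

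\begin{proof}
Since $\Xi$ commutes with $D$, equation \eqref{eq:S1} reads
\[
S_1\T_*S_1^{-1}=e^{\sigma(-\Lambda D+\Xi)}R,\qquad R=e^{-\sigma\Xi}U .
\]
Keep the Taylor coefficients of $P,Q,\Xi,\hat\eps,\hat\theta$ fixed. In the seven exponentials defining $R$, replace $\rho$ by $z$, and replace the explicit $\sigma$ and $\nu$ by $\sigma'$ and $1-\sigma'$. Call the result $R(z,\sigma')$.

There is $z_0\ge(C\Lambda^C)^{-1}$ such that all exponents, including those of $S_2$, have $\|\cdot\|_{30}\le1/8$ for complex $|z|\le z_0$ and $|\sigma'|\le2$. By Lemma \ref{lem:conj}, $(\partial_zR)R^{-1}$ is represented on this set by an analytic interaction $\Psi(z,\sigma')$ with $\|\Psi\|_{10}\le C\Lambda^C$.

We may subtract from $\Psi$ any interaction that represents the zero operator. Since $R(z,0)=1$, we may subtract $\Psi(z,0)$. By the Schwarz lemma, this gains a factor $\sigma$ at $\sigma'=\sigma$. By \eqref{eq:U}, we may then subtract the Taylor polynomial of degree three in $z$. What remains has norm at most $C\Lambda^C\sigma|z|^4$ for $|z|\le z_0/2$. Integrating over $z\in[0,\rho]$ and conjugating by $S_2$, we find that $R''=S_2^{-1}RS_2$ is $C\Lambda^C\sigma\rho^5$-small.

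Similarly, $S_2^{-1}(-\Lambda D+\Xi)S_2+h/\sigma$ is represented by an interaction that is analytic in $|\rho|\le z_0$, with $\|\cdot\|_1\le C\Lambda^C$. By \eqref{eq:S2} and \eqref{eq:G}, its Taylor polynomial of degree four represents $\sum_k\rho^kG_k$. Let $\Phi$ be $\sigma$ times the Taylor remainder. The stated bounds follow from $\sigma\rho\le\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We verify \eqref{eq:form}, first for $\T_*$. Let $\rho_0$ be a small absolute constant.

Suppose that $\rho\le\rho_0$. If $\lambda\le1$, then $\Lambda\le2$. If $\lambda\ge1$, then $\rho$ and $\eps$ are comparable by \eqref{eq:rho}. Since $\lambda\le(\log\eps)^2$, in both cases $\Lambda\le C(\log\rho)^2$. Hence $C\Lambda^C\rho^{1/4}$ can be made as small as we wish by the choice of $\rho_0$. We also have
\[
1\le b/\eps\le\Lambda/\rho+2\le\rho^{-2},
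\]
so \eqref{eq:b} holds. Lemmas \ref{lem:tune} and \ref{lem:rem} now give \eqref{eq:form} for $\T_*$, with $R'=1$.

Now fix this $\rho_0$, and suppose that $\rho\ge\rho_0$. Put $\lambda'=2\tanh(\lambda/2)$. By \eqref{eq:rho} we have $\lambda'\le\eps/\rho_0$, so $\lambda=\lambda'+O(\eps^3)$. This time we take $b=\eps/\rho$, which satisfies \eqref{eq:b}. Then \eqref{eq:h} and \eqref{eq:rho} give
\[
-h=-\lambda'D-2\eps(1-\rho)N+\eps(X-\rho L).
\]
Consider
\[
R(z)=e^{zh}e^{-z\lambda D}e^{z\theta_*N}e^{z\eps(X-\rho L)},\qquad0\le z\le1 .
\]
Its four exponents are $O(\eps)$. By Lemma \ref{lem:conj}, the operator $R'(z)R(z)^{-1}$ equals
\[
(\lambda'-\lambda)D+\bigl(\theta_*+2\eps(1-\rho)\bigr)N
\]
plus an interaction of norm $O(\eps^2)$. The $\vartheta_k$ are continuous and vanish at $0$, so $\theta_*+2\eps(1-\rho)=o(\eps)$ uniformly in $\rho\ge\rho_0$. Thus $R(1)$ is $o(\eps)$-small, while $\delta\ge c_0\rho_0^{7/2}\eps$. For small $\eps_0$ we obtain \eqref{eq:form} for $\T_*$, with $S=R'=1$, $B=-h$ and $R''=R(1)$.

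Finally, $\T=e^{(\theta-\theta_*)N}\T_*$. In both cases, Lemma \ref{lem:conj} shows that $R':=Se^{(\theta-\theta_*)N}S^{-1}$ is $C|\theta-\theta_*|$-small. This is at most $\delta/4$ if $c$ is small enough. So \eqref{eq:form} holds for $\T$, and Proposition \ref{prop:criterion} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADHH} D. Abanin, W. De Roeck, W. W. Ho and F. Huveneers. A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems. \emph{Comm. Math. Phys.} 354 (2017), 809--827.

\bibitem{CFHLB} S. N. Coppersmith, D. S. Fisher, B. I. Halperin, P. A. Lee and W. F. Brinkman. Dislocations and the commensurate-incommensurate transition in two dimensions. \emph{Phys. Rev. Lett.} 46 (1981), 549--552.

\bibitem{DFFR} N. Datta, R. Fern\'andez, J. Fr\"ohlich and L. Rey-Bellet. Low-temperature phase diagrams of quantum lattice systems II. \emph{Helv. Phys. Acta} 69 (1996), 752--820.

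\bibitem{DS} E. I. Dinaburg and Ya. G. Sinai. An analysis of ANNNI model by Peierls' contour method. \emph{Comm. Math. Phys.} 98 (1985), 119--144.

\bibitem{DSh} R. L. Dobrushin and S. B. Shlosman. Completely analytical interactions: constructive description. \emph{J. Stat. Phys.} 46 (1987), 983--1014.

\bibitem{E} R. J. Elliott. Phenomenological discussion of magnetic ordering in the heavy rare-earth metals. \emph{Phys. Rev.} 124 (1961), 346--353.

\bibitem{FS} M. E. Fisher and W. Selke. Infinitely many commensurate phases in a simple Ising model. \emph{Phys. Rev. Lett.} 44 (1980), 1502--1505.

\bibitem{G} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}, 2nd edition. De Gruyter, 2011.

\bibitem{HLSS} R. M. Hornreich, R. Liebmann, H. G. Schuster and W. Selke. Lifshitz points in Ising systems. \emph{Z. Phys. B} 35 (1979), 91--97.

\bibitem{HC} Y. Hu and P. Charbonneau. Resolving the two-dimensional ANNNI model using transfer matrices. arXiv:2012.09747.

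\bibitem{KST} H. Katsura, D. Schuricht and M. Takahashi. Exact ground states and topological order in interacting Kitaev/Majorana chains. \emph{Phys. Rev. B} 92 (2015), 115137.

\bibitem{KM} S. Keiser and J. Machta. High resolution study of the 2D ANNNI model using a two-replica cluster algorithm and population annealing. arXiv:2606.00882.

\bibitem{KP} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103 (1986), 491--498.

\bibitem{MO} F. Martinelli and E. Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region I: the attractive case. \emph{Comm. Math. Phys.} 161 (1994), 447--486.

\bibitem{PE} I. Peschel and V. J. Emery. Calculation of spin correlations in two-dimensional Ising systems from one-dimensional kinetic models. \emph{Z. Phys. B} 43 (1981), 241--249.

\bibitem{S} W. Selke. The ANNNI model: theoretical analysis and experimental application. \emph{Phys. Rep.} 170 (1988), 213--264.

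\bibitem{SF} W. Selke and M. E. Fisher. Two-dimensional Ising models with competing interaction: a Monte Carlo study. \emph{Z. Phys. B} 40 (1980), 71--77.

\bibitem{VB} J. Villain and P. Bak. Two-dimensional Ising model with competing interactions: floating phase, walls and dislocations. \emph{J. Physique} 42 (1981), 657--668.

\bibitem{Y} D. A. Yarotsky. Ground states in relatively bounded quantum perturbations of classical lattice systems. \emph{Comm. Math. Phys.} 261 (2006), 799--819.

\end{thebibliography}

\end{document}
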